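\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{lem}{\sc Lemma}[section]
\newtheorem{thm}[lem]{\sc Theorem}
\newtheorem{prop}[lem]{\sc Proposition}
\newtheorem{cor}[lem]{\sc Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{\sc Definition}
\newtheorem{rmk}[lem]{\sc Remark}

\newcommand{\bbC}{\mathbb C}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\ddbar}{\sqrt{-1}\partial\bar\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\step}[2]{\par\medskip\noindent\textbf{Step #1: #2.}\ }

\title{Infinite branched coverings of Stein surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every covering of a normal Stein surface branched over an
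analytic set is Stein, with no assumption on its local monodromy. This
removes the finiteness hypothesis from a theorem of Le Barz in dimension two;
in higher dimension the statement is false. As a consequence, the theorem of
Col\c{t}oiu and Tib\u{a}r on the universal covering of a punctured surface
singularity extends to all infinite coverings.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We show that a branched covering of a Stein surface is Stein. The covering
may have infinitely many sheets, it need not be Galois, and its local
monodromy is arbitrary. As an application, we determine all the Stein
coverings of the complement of a discrete set in a normal Stein surface.
\smallskip

Let $X$ be a normal Stein space, let $C\subset X$ be a nowhere dense analytic
subset containing the singular points, and let $q:Y^\circ\to X\setminus C$ be
a connected covering. A \emph{branch} over $x\in X$ is a connected component
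of the restriction of this covering to a small neighborhood of $x$. Adding one
point for each branch of finite degree gives a normal complex space $Y\to X$,
the \emph{completion} of $Y^\circ$; see Definition~\ref{completion}. This is
the usual way of attaching a Riemann domain to a multivalued function: the
algebraic branch points belong to the domain and the others do not.

Stein \cite{Ste56} proved that an unbranched covering of a Stein space is
Stein. Le Barz \cite{LB76} obtained the same conclusion for branched coverings
all of whose branches have finite degree. This hypothesis is restrictive at the
singular points of $C$. For instance, let $C\subset\bbC^2$ consist of three
lines through the origin, and take the Galois covering given by the $(2,3,7)$
triangle group. Its branching orders along the lines are finite, but its branch
over the origin is infinite. As far as we know, it has remained open whether
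the hypothesis is needed, even over $\bbC^2$. Here is the answer.

\begin{thm}[Theorem~\ref{main}]\label{mainintro}
Let $X$ be a normal Stein surface, and let $C\subset X$ be a nowhere dense
analytic subset containing the singular points. Then the completion of every
connected covering of $X\setminus C$ is Stein.
\end{thm}

The restriction on the dimension is sharp. For every $n\geq3$, there is a
covering of the complement of a hypersurface in $\bbC^n$ whose completion is
smooth and not Stein; see Proposition~\ref{example}. In any dimension, the
conclusion holds if $X$ is smooth and $C$ has simple normal crossings; see
Remark~\ref{snc}.
\smallskip

The case where $C$ is discrete is already of interest. Col\c{t}oiu and
Tib\u{a}r \cite{CT03} proved that the universal covering of a small punctured
Stein neighborhood of a normal surface singularity is Stein if the local
fundamental group is infinite. They construct a Stein covering when the link
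has infinite first homology, and they reduce to this case by means of
three-dimensional topology. We obtain the following classification.

\begin{thm}[Corollary~\ref{isolated}]\label{isolatedintro}
Let $S$ be a discrete closed subset of a normal Stein surface $X$, containing
the singular points. A connected covering of $X\setminus S$ is Stein if and
only if all its branches over $S$ are infinite. In particular, every infinite
connected covering of a small punctured ball in a normal surface is Stein.
\end{thm}

Col\c{t}oiu asked whether every open subset of a normal Stein surface has an
envelope of holomorphy \cite[Section~4]{Col09}. We do not settle that question
in general. Theorem~\ref{isolatedintro} gives a positive answer for domains
whose fundamental group has infinite index at each singular point; see
Corollary~\ref{envelope}.
\medskip

\noindent
The proof of Theorem~\ref{mainintro} consists in bounding the plurisubharmonic
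(psh) hulls of compact subsets of $Y$. It has two parts. Let $\Sigma$ be the
discrete set of points of $C$ at which $X$ is singular or $C$ is not a smooth
curve.

The first part controls the hulls away from $\Sigma$. Some global argument is
required here, since a locally Stein branched Riemann domain over $\bbC^2$ need
not be Stein \cite{For78}. As in \cite{Nap90}, we smooth the distance function
of the covering. We use a metric of Poincar\'e type along the divisors which
are missing from $Y$, so that the estimates do not depend on the branching
orders. As in \cite{CD07}, the loss of positivity is compensated by a function
with poles along the exceptional curves of a resolution.

The second part shows that a hull cannot approach a point $x\in\Sigma$ inside
an infinite branch. Such a branch is a union of pieces, each fibered over a
covering of a punctured exceptional curve $E_i$. By the local maximum
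principle, a hull which enters a piece far from its generating compact set
must enter all the adjacent pieces. If the hulls approach $x$, we deduce that
there are finitely many pieces, and that their bases have finite degree. The
total degrees $d_i$ over the curves $E_i$ then satisfy
\begin{equation}\label{degrees}
\Big(\sum_jd_jE_j\Big)\cdot E_i\geq0\qquad\text{for every }i,
\end{equation}
which is impossible because the intersection form is negative definite. This
last computation is a version of Neumann's obstruction to immersed surfaces in
graph manifolds \cite{Neu01}.
\smallskip

\noindent\textbf{Organization of the article.}
Section~\ref{prelim} contains the definitions, the properties of hulls that we
need, and the choice of a resolution. The two parts of the argument are carried
out in Sections~\ref{hullsI} and~\ref{hullsII}. In Section~\ref{conclusion} we
prove Theorem~\ref{mainintro} and its corollaries. The appendix gives the
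counterexample in higher dimension.

\section{Preliminaries}\label{prelim}

Complex spaces are reduced and countable at infinity, and $X$ is connected.

\subsection{Branched coverings}
Let $X$ be a normal complex space, and let $C$ be a nowhere dense closed
analytic subset containing its singular points. Every point $x\in X$ has a
fundamental system of Stein neighborhoods $B$ such that the sets
$B\setminus C$ are connected and their inclusions induce isomorphisms of
fundamental groups; see \cite{Pri67}. One can take small balls in a local
embedding. We call these neighborhoods \emph{good}.

Let $q:Y^\circ\to X\setminus C$ be a connected covering. A \emph{branch} over
$x$ is a connected component of $q^{-1}(B\setminus C)$, for $B$ good. It is
\emph{finite} or \emph{infinite} according to its degree. By the theorem of
Grauert and Remmert \cite{GR58}, a finite branch extends uniquely to a normal
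complex space which is finite over $B$. This space has one point over $x$.

\begin{defn}\label{completion}
The \emph{completion} of $Y^\circ$ is the normal complex space $Y$ obtained by
gluing to $Y^\circ$ the extensions of all its finite branches.
\end{defn}

\noindent Distinct branches over a point are disjoint, so $Y$ is Hausdorff. The
projection extends to a holomorphic map $q:Y\to X$ with discrete fibers.
Topologically, $Y$ is obtained from Fox's completion \cite{Fox57} by omitting
the points which correspond to infinite branches.

\subsection{Hulls}
For compact subsets $A\subset L$ of a complex space $Y$, set
\[
H(A,L):=\big\{y\in L:\ u(y)\leq\max\nolimits_Au\ \text{ for every continuous
psh function $u$ near $L$}\big\}.
\]
This set is compact. If a compact set $K\subset L$ misses $H(A,L)$, then there
is a continuous psh function $v\geq0$ near $L$ which vanishes on $A$ and is
positive on $K$: take the maximum of finitely many functions.

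The next statement is the psh form of Rossi's local maximum principle
\cite{Ros60}. The supremum over the empty set is $-\infty$.

\begin{lem}\label{localmax}
Let $H=H(A,L)$, and let $O\subset Y$ be open. If $u$ is continuous and psh near
$H\cap\ol O$, then
\[
\sup_{H\cap\ol O}u=\sup_{H\cap\ol O\cap(A\cup\partial O)}u.
\]
\end{lem}

\begin{proof}
Otherwise, after adding a constant, $u$ is negative on the second set and
positive at a point $y_0$ of the first. The compact set
$H\cap\ol O\cap\{u\geq0\}$ then lies in $O\setminus A$. Choose a relatively
compact open neighborhood $O'$ of it, whose closure lies in $O\setminus A$ and
in the domain of $u$. We have $u<0$ on $H\cap\partial O'$.

The compact set $L\cap\partial O'\cap\{u\geq0\}$ therefore misses $H$. Hence
there is a continuous psh function $v\geq0$ near $L$, vanishing on $A$, with
$v>u$ on $L\cap\partial O'$. The function equal to $\max(u,v)$ in $O'$ and to
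$v$ elsewhere is continuous and psh near $L$. It vanishes on $A$ and is
positive at $y_0\in H$, a contradiction.
\end{proof}

\begin{lem}\label{projection}
In the same setting, let $r$ be a holomorphic map from a neighborhood of
$H\cap\ol O$ to a Riemann surface. Then the boundary of the compact set
$r(H\cap\ol O)$ is contained in $r\big(H\cap\ol O\cap(A\cup\partial O)\big)$.
\end{lem}

\begin{proof}
Suppose that a boundary point lies outside the latter compact set. Choose a
coordinate disc $\{|\zeta|\leq1\}$ centered at this point and disjoint from
that set. Pick $\zeta_0\notin r(H\cap\ol O)$ with $|\zeta_0|<1/3$. The function
$-\log|\zeta\circ r-\zeta_0|$ is greater than $\log3$ over the center, and at
most $\log(3/2)$ over the unit circle. This contradicts Lemma~\ref{localmax}
for the open set $O\cap r^{-1}(\{|\zeta|<1\})$.
\end{proof}

We recall a theorem of Andreotti and Narasimhan \cite{AN64}: a $K$-complete
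complex space with a continuous psh exhaustion function is Stein. A space which
maps holomorphically with discrete fibers to a Stein space is $K$-complete.

\begin{lem}\label{criterion}
Assume that $Y$ maps holomorphically with discrete fibers to a Stein space. If
$\bigcup_LH(A,L)$ is relatively compact for every compact set $A\subset Y$,
then $Y$ is Stein.
\end{lem}

\begin{proof}
Choose an exhaustion by compact sets $A_k$ such that
$H(A_k,L)\subset\operatorname{int}A_{k+1}$ for all $L$. There are continuous
psh functions $u_k\geq0$ near $A_{k+3}$ which vanish on $A_k$ and are positive
on $A_{k+3}\setminus\operatorname{int}A_{k+1}$. Multiplying them successively
by large constants, we arrange that
\[
u_k>\max(k,u_{k-1})\qquad\text{on }A_{k+2}\setminus\operatorname{int}A_{k+1}.
\]
Set $u(y):=\max\{u_k(y):y\in\operatorname{int}A_{k+3}\}$. Locally, only
finitely many terms are nonzero. Near the boundary of
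$\operatorname{int}A_{k+3}$ we have $u_k<u_{k+1}$. Thus $u$ is a continuous psh
exhaustion function.
\end{proof}

\subsection{The resolution}\label{resolution}
From now on, and until the appendix, $X$ is a normal Stein surface. Recall that
$\Sigma$ is the discrete set of points of $C$ at which $X$ is singular or $C$ is
not a smooth curve. It includes the isolated points of $C$.

We use Grauert's linearization theorem \cite{Gra62}; see also \cite{MS11}. It
states that a smooth compact curve of genus $g$ in a complex surface, with
self-intersection less than $\min(0,4-4g)$, has a neighborhood biholomorphic to
a neighborhood of the zero section of its normal bundle.

\begin{lem}\label{linear}
There is a resolution $\pi:\wt X\to X$, which is an isomorphism over
$X\setminus\Sigma$, with the following properties.
\begin{enumerate}[\rm (i)]
\item The sets $D:=\pi^{-1}(C)$ and $E:=\pi^{-1}(\Sigma)$ are divisors with
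simple normal crossings. Two components of $D$ meet in at most one point, which
belongs to $E$.
\item Each component $E_i$ of $E$ has a neighborhood biholomorphic to a
neighborhood of the zero section of a line bundle $p_i:L_i\to E_i$. The other
components of $D$ meet this neighborhood in fibers.
\end{enumerate}
\end{lem}

\begin{proof}
Start with a log resolution which has an exceptional curve over each point of
$\Sigma$. Blow up general points of the exceptional curves until they all
satisfy Grauert's inequality. Finally, blow up each double point of $D$.

Blowing up a point of the zero section of a line bundle gives, near the strict
transform of that section, another line bundle in which the new curve is a
fiber. This proves (ii) for the old curves. A new curve has a neighborhood in
the blow-up of $\bbC^2$, and its two neighbors are the strict transforms of the
axes. This proves (ii) for the new curves.
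\end{proof}

We identify $X\setminus\Sigma$ with $\wt X\setminus E$, and we fix a complete
Hermitian metric $\omega$ on $\wt X$. Two further facts from \cite{Gra62} will
be used. First, the intersection matrix of the curves over a point of $\Sigma$
is negative definite. Second, $\mathcal O(-\sum m_iE_i)$ is $\pi$-ample for
suitable integers $m_i>0$. Since $X$ is Stein, it follows that over any
relatively compact open set $X'\subset X$ there is a function $\varphi$, smooth
outside $E$, such that
\begin{equation}\label{phi}
\ddbar\varphi\geq\omega,\qquad\varphi=\sum_im_i\log|\sigma_i|+O(1).
\end{equation}
Here $\sigma_i$ is the canonical section of $\mathcal O(E_i)$, measured with a
smooth metric.

\section{Compactness of hulls, I}\label{hullsI}

Let $q:Y\to X$ be the completion of a connected covering of $X\setminus C$. The
following result bounds the hulls away from $\Sigma$.

\begin{thm}\label{exhaustion}
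For every relatively compact open set $X'\subset X$, there is a continuous psh
function $F$ on $q^{-1}(X')$ such that
\[
\{F\leq c\}\cap q^{-1}(K)
\]
is compact for every real number $c$ and every compact set
$K\subset X'\setminus\Sigma$.
\end{thm}

\begin{proof}
Set $Y^*:=Y\setminus q^{-1}(\Sigma)$, and regard $q$ as a map from $Y^*$ to
$\wt X$.

\step{1}{Local models}
Choose a locally finite family of smooth tubular neighborhoods $T_k$ of the
components $D_k$ of $D$, such that the other components meet $T_k$ in fibers.
The meridian of $D_k$ is central in $\pi_1(T_k\setminus D)$. On a connected
component of $q^{-1}(T_k\setminus D)$, it therefore has the same order, finite
or infinite, at all points. We say that $D_k$ is \emph{filled} on this
component if the order is finite and $D_k\not\subset E$. Otherwise $D_k$ is
\emph{unfilled}.

Let $U=\{|z_1|<1,|z_2|<1\}$ be a small coordinate bidisc in which $D$ is a
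union of axes, possibly empty. A connected covering of $U\setminus D$
corresponds to a subgroup of the free abelian group generated by the meridians.
It follows that each connected component $V$ of $q^{-1}(U)$ in $Y^*$ has the
form
\begin{equation}\label{model}
V=(\Omega_1\times\Omega_2)/\Lambda.
\end{equation}
If $\{z_a=0\}$ is an unfilled component of $D$, then $\Omega_a$ is the
half-plane $\{\operatorname{Re}\log z_a<0\}$. Otherwise $\Omega_a$ is a disc
with coordinate $z_a^{1/m}$, for some $m\geq1$. The group $\Lambda$ acts by
imaginary translations on the half-planes and by rotations on the discs.

\step{2}{A proper distance function}
Choose smooth functions $b_k\geq1$ on $\wt X\setminus D_k$, equal to $1$
outside a smaller closed tube, such that $b_k+\log|z|$ is smooth for each local
equation $z$ of $D_k$. Define $\beta_k$ on $Y^*$ to be $b_k\circ q$ on the
components of $q^{-1}(T_k)$ where $D_k$ is unfilled, and $1$ elsewhere. Set
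\[
g:=q^*\omega+\sum_k\beta_k^{-2}\sqrt{-1}\,\partial\beta_k\wedge\bar\partial\beta_k .
\]
In the model \eqref{model}, over $\{|z_1|,|z_2|\leq3/4\}$, this metric is
equivalent to a product. The factors are the Poincar\'e metric on each
half-plane and the pullback of $|dz_a|^2$ on each disc. The constants depend on
$U$, but not on $V$.

The length distance of $g$ induces the topology of $Y^*$, and it is complete.
Indeed, a Cauchy sequence projects to a convergent sequence in $\wt X$. It thus
eventually stays in one set $V$, where it converges by the description of $g$.
Since $Y^*$ is connected and locally compact, the Hopf--Rinow theorem shows
that the distance $d$ from a base point is a proper function on $Y^*$.

\step{3}{Smoothing}
We define a function $\rho_V$ on the part of $V$ over
$\{|z_1|,|z_2|<1/2\}$. Lift $d$ to $\Omega_1\times\Omega_2$ and set the disc
coordinates equal to zero. Then convolve in each half-plane with a fixed smooth
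probability kernel of small support, which depends only on the hyperbolic
distance. The result is invariant under $\Lambda$, so it descends to $V$.

The disc factors have bounded diameter, independently of $m$, and $d$ is
Lipschitz. Hence $\rho_V-d$ is bounded. The forms $d\rho_V$ and
$\ddbar\rho_V$ are bounded with respect to $g$, because they involve only the
half-plane factors. All these bounds are independent of $V$.

Cover $\pi^{-1}(\ol{X'})$ by finitely many of the smaller bidiscs, and patch
the functions $\rho_V$ with the pullback of a subordinate partition of unity.
The differences of the $\rho_V$ are bounded on overlaps. We obtain a continuous
function $\rho$ on $Y^*\cap q^{-1}(X')$, smooth on $Y^\circ$, and a constant
$C_1$ such that
\begin{equation}\label{rho}
|\rho-d|\leq C_1,\qquad\ddbar\rho\geq-C_1g.
\end{equation}

\step{4}{The psh function}
Over $X'$, only finitely many $\beta_k$ are nonconstant, and we keep only these
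in the sums. For some constant $C_2$, they satisfy
\[
\ddbar\beta_k\geq-C_2q^*\omega,\qquad
\ddbar(-\log\beta_k)\geq
\beta_k^{-2}\sqrt{-1}\,\partial\beta_k\wedge\bar\partial\beta_k-C_2q^*\omega .
\]
By \eqref{phi} and \eqref{rho}, the function
\[
F_0:=\rho+\sum_k(\beta_k-C_1\log\beta_k)+C_3\,\varphi\circ q
\]
is psh on $Y^\circ\cap q^{-1}(X')$ if $C_3\geq2$ is large enough. It is
continuous on the normal space $Y^*\cap q^{-1}(X')$, hence psh there.

A point $y\in q^{-1}(\Sigma\cap X')$ corresponds to a finite branch. Near $y$,
the only unfilled divisors are the exceptional curves $E_i$, and
$d=O(1+\sum_i\log\beta_i)$. Since $C_3m_i\geq2$, the function $F_0$ tends to
$-\infty$ at $y$. Thus $F:=\max(F_0,0)$ extends by zero to a continuous psh
function on $q^{-1}(X')$.

Finally, $F-d$ is bounded below over each compact subset of
$X'\setminus\Sigma$. The theorem follows from the properness of $d$.
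\end{proof}

\begin{rmk}\label{snc}
Let $X$ be a Stein manifold of any dimension, and let $C$ be a divisor with
simple normal crossings. A branch is then finite exactly when all the local
meridians have finite order on it. The proof above applies with $n$ factors in
\eqref{model}, with $\Sigma=\emptyset$, and with a smooth strictly psh function
$\varphi$. The hulls of a compact set $A$ project into the holomorphic hull of
$q(A)$, and $F$ is at most $\max_AF$ on them. By Lemma~\ref{criterion}, the
completion is Stein.
\end{rmk}

\section{Compactness of hulls, II}\label{hullsII}

\noindent We now work near a point $x\in\Sigma$. In this section, the $E_i$ are
the components of $\pi^{-1}(x)$. A point where $E_i$ meets another component of
$D$ is called a \emph{node} if that component is exceptional, and an
\emph{arrow} otherwise. Let $E_i^\circ$ be the complement of the nodes and
arrows in $E_i$. We make three choices, in the following order.

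\begin{enumerate}[(1)]
\item Equip $L_i$ with a Hermitian metric such that the function
$\tau_i(v):=-\log|v|$ satisfies
\begin{equation}\label{tau}
\ddbar\tau_i=-p_i^*\kappa_i
\end{equation}
outside the zero section, where $\kappa_i\geq0$ has compact support in
$E_i^\circ$. Scale the metrics so that the disc bundles $N_i:=\{|v|<1\}$ are
thin. Their union $N$ is a plumbing neighborhood of $\pi^{-1}(x)$, and the
components of $q^{-1}(N\setminus D)$ correspond to the branches over $x$.
\smallskip

\item Choose small disjoint open discs in $E_i$ around the nodes and arrows,
with closures disjoint from the support of $\kappa_i$. Let $K_i$ be their
complement. We write $\Delta_{ij}\subset E_i$ for the disc at the node
$E_i\cap E_j$, and we take it so small that
$\ol{N_i}\cap p_i^{-1}(\ol{\Delta_{ij}})\subset N_j$. In particular, the circle
$\partial N_i\cap E_j$ lies in the interior of $K_j$.
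\smallskip

\item Choose an open neighborhood $B\Subset N$ of $\pi^{-1}(x)$ so small that
$\partial N_i\cap\ol B$ is a disjoint union of sets $S_{ij}$, one near each of
these circles, with
\begin{equation}\label{lateral}
p_i(S_{ij})\subset\Delta_{ij},\qquad p_j(S_{ij})\subset K_j.
\end{equation}
\end{enumerate}
We also write $N$ and $B$ for their images in $X$.
\medskip

Fix an infinite branch over $x$, and let $Z$ be the corresponding connected
component of $q^{-1}(N)$ in $Y$. It has no point over $x$. Our goal is the
following statement.

\begin{thm}\label{depth}
For every compact set $A\subset Y$, there is a neighborhood of $x$ which misses
$q(H(A,L)\cap Z)$ for all compact sets $L\supset A$.
\end{thm}

We first describe $Z$. A \emph{piece} over $E_i$ is a connected component $P$
of $Z\cap q^{-1}(N_i\setminus E)$. Set $P^\circ:=P\cap Y^\circ$. The image of
$\pi_1(P^\circ)$ in $\pi_1(E_i^\circ)$ defines a covering
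$R^\circ\to E_i^\circ$, which we call the \emph{base} of $P$. The induced map
$r:P^\circ\to R^\circ$ is a fiber bundle. Its fiber is a connected covering of
the punctured disc.

The preimage $R^c\subset R^\circ$ of $K_i$ is the \emph{core}. It is connected,
since $K_i$ is a deformation retract of $E_i^\circ$. The components of
$R^\circ\setminus R^c$ are the \emph{cusps}. Each is a punctured disc or a
half-plane, and its preimage in $P^\circ$ is connected.

A cusp over an arrow is \emph{filled} if the corresponding component of $D$ is
filled on this preimage, in the sense of Section~\ref{hullsI}. Such a cusp is a
punctured disc. Adding the centers of the filled cusps to $R^\circ$ gives a
Riemann surface $R$, and $r$ extends to a holomorphic map $r:P\to R$.

Near a node, $(p_i,p_j)$ are local coordinates, and $D$ is the union of the
axes. Consider the components in $Z$ of the preimage of the bidisc
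$\Delta_{ij}\times\Delta_{ji}$ with its axes removed. They correspond
bijectively to the cusps over this node of the pieces over $E_i$. They also
correspond to those of the pieces over $E_j$. These components are the edges
of a connected graph $\mathcal G$ whose vertices are the pieces.

\begin{lem}\label{topology}
The following three properties cannot hold simultaneously:
\begin{enumerate}[\rm (i)]
\item there are finitely many pieces;
\item the base of every piece has finite degree;
\item every cusp over an arrow is filled.
\end{enumerate}
\end{lem}

\begin{proof}
Assume that they hold. Let $P$ be a piece over $E_i$. Near a node or an arrow,
choose a coordinate $z$ on $E_i$ and a linear fiber coordinate $w$ on $L_i$. A
cusp of $P$ determines a subgroup $\Lambda$ of the fundamental group $\bbZ^2$
of $\{zw\neq0\}$. By (ii), its projection to the first factor is nonzero.
Hence $\Lambda$ has rank two if the fiber of $P$ has finite degree, and rank
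one if the fiber is a half-plane.

The two ends of an edge determine the same subgroup, up to exchanging the
factors. Since $\mathcal G$ is connected, all pieces have fibers of the same
type. The branch is infinite, so (i) and (ii) imply that all fibers are
half-planes. Each group $\Lambda$ thus has a unique generator $(m,n)$ with
$m>0$. The integer $m$ is the degree of the cusp. Over a node, $|n|$ is the
degree of the cusp at the other end of the edge. Over an arrow, $n=0$ by (iii).

Since its fibers are contractible, $P^\circ\to R^\circ$ has a continuous
section. This gives a nowhere vanishing continuous section of the pullback of
$L_i$ to $R^\circ$. Its winding number at a cusp is the corresponding integer
$n$. The sum of these numbers is the degree of the pullback of $L_i$ to the
compactification of $R^\circ$. If $d_P$ is the degree of the base, we obtain
\[
-d_P\,E_i^2=-\sum_{\text{cusps}}n\leq\sum_{\text{cusps over nodes}}|n|.
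\]
Let $d_i>0$ be the sum of the $d_P$ over all pieces over $E_i$. The degrees of
all the cusps lying over a given puncture of $E_j^\circ$ add up to $d_j$.
Summing the last inequality therefore gives
\[
-d_i\,E_i^2\leq\sum_{j\neq i}d_j\,E_i\cdot E_j,
\]
which is \eqref{degrees}. It follows that $(\sum d_iE_i)^2\geq0$, contrary to
negative definiteness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{depth}]
In this proof, a \emph{hull} is a set $H=H(A,L)$, with $A$ fixed and $L$
arbitrary. Every hull projects into the holomorphic hull of $q(A)$, which is
compact. By Theorem~\ref{exhaustion}, there is a compact set $A'\supset A$
which contains $H\cap q^{-1}(\partial B)$ for all hulls $H$.

For a piece $P$ over $E_i$, set
\[
O_P:=P\cap q^{-1}(B),\qquad H_P:=H\cap\ol{O_P}.
\]
The sets $\ol{O_P}$ lie in $Z$ and form a locally finite family in $Y$. By
enlarging the disc bundle $N_i$ slightly, we extend $r$ and $\tau_i$ to a
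neighborhood of $\ol{O_P}$. We have
\begin{equation}\label{boundary}
H_P\cap(A\cup\partial O_P)\subset A'\cup\bigcup_jq^{-1}(S_{ij}).
\end{equation}
By Lemma~\ref{projection}, every boundary point of $r(H_P)$ in $R$ is the image
of a point in the left-hand side. By \eqref{lateral}, the points over $S_{ij}$
are mapped into the cusps over nodes.

\step{1}{The projection to a core}
For every piece $P$, there is a compact set $K_P\subset R^c$ such that
\begin{equation}\label{core}
r(H_P)\cap R^c\subset K_P\qquad\text{for all hulls }H.
\end{equation}
Indeed, a connected component of $R^c\setminus r(A'\cap\ol{O_P})$ contains no
boundary point of $r(H_P)$. If it meets $r(H_P)$, it is therefore contained in
this compact set. In a connected surface with boundary, the union of a compact
set and the relatively compact components of its complement is compact. We take
this union for $K_P$.

\step{2}{Finiteness of the active pieces}
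Call $P$ \emph{active for} $H$ if $r(H_P)$ meets the core. We claim that only
finitely many pieces are active for at least one hull.

Let $\mathcal P_0$ be a finite nonempty set of pieces which contains all those
with $\ol{O_P}\cap A'\neq\emptyset$. Suppose that $P\notin\mathcal P_0$ is
active for $H$. Its core contains no boundary point of $r(H_P)$, so it lies in
the interior of $r(H_P)$.

Take any cusp of $P$ over a node $E_i\cap E_j$, and let $P'$ be the piece at
the other end of the corresponding edge. The cusp meets $r(H_P)$ and is not
relatively compact in $R$. It therefore contains a boundary point of $r(H_P)$.
This point is the image of some $y\in H_P$ over $S_{ij}$. By choice (2) and
\eqref{lateral}, the point $y$ belongs to $H_{P'}$ and projects to the core of
$P'$. Thus $P'$ is active for $H$.

Moreover, $y$ projects into $K_{P'}$. Its projection also lies in the
\emph{enlarged cusp} associated with the edge. By this we mean the
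corresponding component of the preimage of a closed punctured disc in $E_j$
which contains $p_j(S_{ij})$ and no other puncture. The enlarged cusps form a
locally finite family. Hence, for a given $P'$, only finitely many edges can
arise in this way, independently of $H$.

We have shown that the pieces outside $\mathcal P_0$ which are active for $H$
form a union of connected components of $\mathcal G\setminus\mathcal P_0$.
These components have finitely many vertices, because $H$ is compact. Each of
them is joined to $\mathcal P_0$ by an edge, and this edge belongs to a finite
set independent of $H$. The claim follows.

\step{3}{A bound for $\tau_i$}
Call a piece $P$ over $E_i$ \emph{deep} if $\tau_i$ is unbounded on
$\bigcup_HH_P$. We claim that
\begin{equation}\label{dense}
P\text{ is deep}\quad\Longrightarrow\quad
\bigcup_Hr(H_P)\text{ is dense in }R.
\end{equation}
Let $G$ be the closure of this union, and suppose that a closed disc
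$\Delta_0\subset R$ misses $G$. We still write $\kappa_i$ for its pullback to
$R$. By \eqref{core}, its support meets $G$ in a compact set. Choose a smooth
form $\mu\geq0$ with compact support in $R\setminus\Delta_0$ such that
$\mu\geq\kappa_i$ near $G$.

The Riemann surface $R\setminus\Delta_0$ has a Green function. The Green
potential of $\mu$ gives a bounded smooth function $\psi$ with
$\ddbar\psi=\mu$. By \eqref{tau}, the function $\tau_i+\psi\circ r$ is psh near
each set $H_P$. On the set \eqref{boundary}, $\tau_i$ is bounded independently
of $H$, since it vanishes over $S_{ij}$. Lemma~\ref{localmax} now shows that
$P$ is not deep.

\step{4}{There are no deep pieces}
Suppose that $P$ is deep. By \eqref{dense}, it is active for some hull. By
\eqref{core} and \eqref{dense}, its core is compact, so its base has finite
degree.

Next, consider a cusp of $P$ over an arrow, and let $z$ be a coordinate on
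$E_i$ centered at the arrow. If the cusp is not filled, then $z$ does not
vanish on the closure of the part of $O_P$ above the cusp. We apply
Lemma~\ref{localmax} to the function $-\log|z|$ on this open set. It shows that
$|z|$ has a positive lower bound on the corresponding part of $H_P$, uniformly
in $H$. This contradicts \eqref{dense}. Hence all cusps of $P$ over arrows are
filled.

Finally, consider a cusp of $P$ over a node $E_i\cap E_j$, with adjacent piece
$P'$, and let $z$ be a coordinate on $E_i$ centered at the node. The part of
$H_P$ above this cusp lies in $H_{P'}$, and $\tau_j=-\log|z|+O(1)$ there. By
\eqref{dense}, the piece $P'$ is deep as well.

Since $\mathcal G$ is connected, all pieces are deep. They are then all active
for some hull, so there are finitely many of them by Step~2. The three
properties of Lemma~\ref{topology} hold, which is a contradiction.

\step{5}{Conclusion}
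If $P$ is not active for $H$, then $r(H_P)$ misses the support of $\kappa_i$,
and $\tau_i$ is pluriharmonic near $H_P$. Lemma~\ref{localmax} and
\eqref{boundary} bound it on $H_P$ by a constant which depends only on $A'$
and $Z$. The remaining pieces belong to the finite set of Step~2, and none of
them is deep.

There is therefore a constant $c>0$ such that $\tau_i\leq c$ on $H_P$, for all
$i$, all pieces $P$ over $E_i$, and all hulls $H$. The sets
$B\cap\{v\in N_i:|v|<e^{-c}\}$ together form a neighborhood of $\pi^{-1}(x)$.
Its image in $X$ has the required property.
\end{proof}

\section{Branched coverings of Stein surfaces}\label{conclusion}

\noindent We can now combine the two bounds.

\begin{thm}\label{main}
Let $X$ be a normal Stein surface, and let $C\subset X$ be a nowhere dense
analytic subset containing the singular points. Then the completion $Y$ of
every connected covering of $X\setminus C$ is Stein.
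\end{thm}

\begin{proof}
We check the hypothesis of Lemma~\ref{criterion}. Let $A\subset Y$ be compact,
and let $K$ be the holomorphic hull of $q(A)$ in $X$. Every hull $H=H(A,L)$
lies in $q^{-1}(K)$. The set $K\cap\Sigma$ is finite. For each of its points
$x$, choose neighborhoods $B_x\Subset N_x$ as in Section~\ref{hullsII}.

Apply Theorem~\ref{exhaustion} to an open set $X'$ which contains $K$ and the
sets $\ol{B_x}$. On every hull we have
\begin{equation}\label{Fbound}
F\leq\max\nolimits_AF.
\end{equation}
In particular, the sets $H\cap q^{-1}(\partial B_x)$ lie in a fixed compact set
$A'\supset A$.

Only finitely many components $Z$ of $q^{-1}(N_x)$ meet
$A'\cap q^{-1}(\ol{B_x})$. For any other component, the set
$Z\cap q^{-1}(B_x)$ misses every hull, by Lemma~\ref{localmax} with $u=0$. If
$Z$ corresponds to a finite branch, then $Z\cap q^{-1}(\ol{B_x})$ is compact.
If it corresponds to an infinite branch, Theorem~\ref{depth} applies.

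Consequently, outside a fixed compact subset of $Y$, all hulls project into a
fixed compact subset of $X'\setminus\Sigma$. By \eqref{Fbound} and
Theorem~\ref{exhaustion}, their union is relatively compact.
\end{proof}

Our first consequence is an existence theorem for multivalued functions with
prescribed monodromy.

\begin{cor}\label{riemann}
For every connected covering $Y^\circ\to X\setminus C$ as above, there is a
multivalued holomorphic function on $X\setminus C$ whose Riemann domain is
$Y^\circ$, and which extends holomorphically to every finite branch.
\end{cor}

\begin{proof}
A fiber of $Y^\circ$ is closed and discrete in the Stein space $Y$. Some
holomorphic function on $Y$ therefore takes distinct values at its points.
\end{proof}

\begin{cor}\label{isolated}
Let $S$ be a discrete closed subset of a normal Stein surface $X$, containing
the singular points. A connected covering $Y^\circ$ of $X\setminus S$ is Stein
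if and only if all its branches over $S$ are infinite. In particular, if $B$ is
a good neighborhood of a point $x$ of a normal surface, then a connected
covering of $B\setminus\{x\}$ is Stein if and only if it is infinite.
\end{cor}

\begin{proof}
If all branches over $S$ are infinite, then $Y^\circ=Y$. Otherwise $Y^\circ$ is
the complement of a nonempty discrete set in the normal surface $Y$. All its
holomorphic functions then extend to $Y$, so it is not holomorphically convex.
For the last statement, note that a connected covering of $B\setminus\{x\}$ has
a single branch over $x$.
\end{proof}

We end with the applications to envelopes of holomorphy and to the Levi
problem. Recall that an envelope of holomorphy of a domain $\Omega$ is a Stein
space which contains $\Omega$ as an open subset and to which every holomorphic
function on $\Omega$ extends uniquely.

\begin{cor}\label{envelope}
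Let $X$ be a normal Stein surface. For each singular point $x$, let $B_x$ be a
good neighborhood, and set $G_x:=\pi_1(B_x\setminus\{x\})$.
\begin{enumerate}[\rm (1)]
\item Let $\Omega\subset X_{\reg}$ be a domain, and let $\Gamma$ be the image
of $\pi_1(\Omega)$ in $\pi_1(X_{\reg})$. Assume that, for every singular point
$x$, the preimage in $G_x$ of every conjugate of $\Gamma$ has infinite index.
Then $\Omega$ has an envelope of holomorphy, and this envelope is smooth.
\smallskip

\item Let $f:W\to X_{\reg}$ be an unbranched Riemann domain which is locally
Stein over $X_{\reg}$. Assume that, for every singular point $x$, the
fundamental group of each component of $f^{-1}(B_x)$ has image of infinite
index in $G_x$. Then $W$ is Stein.
\end{enumerate}
\end{cor}

\begin{proof}
(1) The covering of $X_{\reg}$ defined by $\Gamma$ has no finite branch over
the singular points. It is a Stein manifold by Corollary~\ref{isolated}, and
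$\Omega$ lifts to an open subset of it. Every domain in a Stein manifold has an
envelope of holomorphy, which is an unbranched Riemann domain over that
manifold \cite{Ros63}.

(2) Each component of $f^{-1}(B_x)$ is a locally Stein unbranched Riemann domain
over an infinite connected covering of $B_x\setminus\{x\}$. This covering is a
Stein manifold by Corollary~\ref{isolated}, so the component is Stein by the
theorem of Docquier and Grauert \cite{DG60}. Thus $W$ is locally Stein over all
of $X$. By \cite{CD07}, a locally Stein unbranched Riemann domain over a Stein
space with isolated singularities is Stein.
\end{proof}

\section{Appendix}

\noindent We show that Theorem~\ref{main} fails in every higher dimension, even
when the branching orders are bounded.

\begin{prop}\label{example}
For every $n\geq3$, there are an algebraic hypersurface $C\subset\bbC^n$ and a
connected covering of $\bbC^n\setminus C$ whose completion is smooth and not
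Stein. Outside a linear subspace of codimension three, its branches are finite
and of bounded degree.
\end{prop}

\begin{proof}
After taking the product with $\bbC^{n-3}$, it suffices to treat $n=3$. Let $T$
be an elliptic curve, and let $\mathcal L$ be a very ample line bundle on
$T\times T$. Denote by $M$ the complement of the zero section in
$\mathcal L^{-1}$. Three general sections of $\mathcal L$ define a finite
morphism $T\times T\to\bbP^2$, hence a finite $\bbC^*$-equivariant map
\[
M\longrightarrow\bbC^3\setminus\{0\}.
\]
It is unbranched outside a cone $C$ over a plane curve.

Let $Y$ be the pullback of $M$ by the covering $T\times\bbC\to T\times T$, and
let $Y^\circ\subset Y$ be the preimage of $\bbC^3\setminus C$. This is a
connected covering of infinite degree. Over a point other than the origin, its
branches are copies of those of $M$. By homogeneity, it has a single branch
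over the origin, which is infinite. Thus $Y$ is the completion of $Y^\circ$.

The part of $Y$ over $T\times\{0\}$ is a closed submanifold. It is the
complement of the zero section in a negative line bundle over $T$, that is, a
normal affine cone with its vertex removed. This surface is not Stein, so
neither is $Y$.
\end{proof}

\end{document}
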